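\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Exp}{\mathop{\mathbb{E}}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\price}{\mathcal{P}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\BPNL}{\mathsf{BP}\!\cdot\!\mathsf{NL}}
\newcommand{\smallheadline}[1]{\medskip\noindent\textbf{#1.}}

\begin{document}

\title{Fooling Nondeterministic Branching Programs and\\ Constant-Depth Circuits of Halfspaces}
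\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We construct an explicit pseudorandom generator for all Boolean functions whose communication matrices
  have small probabilistic rank at every cut of the input.
  For $n$ variables, probabilistic rank $r$ and error $\epsilon$,
  the seed length is $\widetilde O(\log^4 r \cdot \log n) \cdot \log(n/\epsilon)$.
  The analysis relies on a recent theorem of OpenAI on the asymptotic spectrum of tensors.
  The generator has the following consequences:
  \begin{enumerate}
    \item
      \emph{Nondeterministic} read-once branching programs of polynomial width, reading their input in a known order,
      are fooled with seed length $\mathrm{polylog}(n) \cdot \log(1/\epsilon)$.
    \item
      The same holds for polynomial-size $\AC^0$ circuits whose inputs are polynomially many halfspaces
      with arbitrary real weights, or symmetric gates.
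    \item
      Arthur--Merlin games whose verifier uses logarithmic space and reads the public coins once
      can be simulated deterministically in polylogarithmic space.
  \end{enumerate}
  To our knowledge, no generator of seed length $n^{o(1)}$ was known for either of the first two classes.
\end{abstract}

\section{Introduction}

This paper connects pseudorandom generators built from communication complexity
with recent lower bounds on probabilistic rank.
We begin with the background on each.

\subsection{Generators from Communication Complexity}

A function $G \colon \bits^s \to \bits^n$ \emph{$\epsilon$-fools} $f \colon \bits^n \to \bits$
if the expectations of $f(G(z))$ and $f(x)$, for uniform $z$ and $x$, differ by at most $\epsilon$.
Nisan \cite{Nis92} fooled read-once branching programs of width $w$ with seed length $O(\log n \cdot \log(nw/\epsilon))$.
Impagliazzo, Nisan and Wigderson \cite{INW94} isolated the reason why this is possible.
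If Alice holds a prefix of the input and Bob holds the rest, then they can evaluate the program with little communication.
Its acceptance matrix is therefore a sum of a few rectangles,
and by the expander mixing lemma Bob's seed may be replaced by a random neighbor of Alice's seed.

The argument breaks down if the matrix is a \emph{union} of $w$ rectangles.
Such a union can be the set intersection matrix,
and even an approximation of that matrix by a signed sum of rectangles needs total weight $2^{\Omega(\sqrt w)}$ \cite{Raz03}.
This obstacle appears in two basic models.

\smallheadline{Nondeterministic Branching Programs}
A nondeterministic read-once branching program is a nonuniform nondeterministic finite automaton.
At polynomial width it can compute every polynomial-size DNF, and every polynomial-size DNF of parities.
The subset construction and Nisan's generator give a seed length linear in the width $w$.
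Approximating the OR by a polynomial reduces the dependence to about $\sqrt w$,
which is still trivial for $w = n^2$.

\smallheadline{Circuits of Halfspaces}
Gopalan, O'Donnell, Wu and Zuckerman \cite{GOWZ10} fooled functions of $s$ halfspaces with a seed length at least linear in $s$.
Kabanets, Koroth, Lu, Myrisiotis and Oliveira \cite{KKLMO20} fooled De Morgan formulas of subquadratic size
over halfspaces or symmetric gates.
Generators for $\AC^0$ circuits augmented with such gates \cite{Vio07,LS11,ST18} limit the number of these gates.
For a single AND of $s$ halfspaces, O'Donnell, Servedio and Tan \cite{OST19}
achieved seed length $\mathrm{poly}(\log s, 1/\epsilon) \cdot \log n$.
One level higher, for a polynomial-size DNF of halfspaces, we know of no earlier generator with seed length $n^{o(1)}$.

\subsection{Probabilistic Rank}

A union of a few rectangles is simple in a different sense.
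There is a random matrix of low rank that agrees with it, at each entry, with high probability.
The least such rank is called the \emph{probabilistic rank} \cite{AW17}.
The approximating matrix may be huge at the entries where it errs, so it cannot be used in the mixing lemma.

Strong lower bounds on probabilistic rank have become available only recently.
Building on the work of OpenAI on the asymptotic spectrum of tensors \cite{Ope26},
Cao, Qi and Wang \cite{CQW26} and Kominers and Thaler \cite{KT26}
proved that the inner product function on $\ell$ bits has probabilistic rank $2^{\Omega(\sqrt \ell)}$ in characteristic different from two.
This places it outside the communication polynomial hierarchy.
Wunderlich \cite{Wun26} extended the method to the signs of integer matrices of bounded height.

\subsection{Main Theorem}

We show that small probabilistic rank can take the place of small communication in the construction of \cite{INW94}.

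\begin{theorem}[informal]
  \label{thm:main-informal}
  There is an explicit generator of seed length $\widetilde O(\log^4 r \cdot \log n) \cdot \log(n/\epsilon)$
  that $\epsilon$-fools every $f \colon \bits^n \to \bits$ with the following property:
  for every $i$, the matrix of $f$ with rows indexed by $(x_1, \dots, x_i)$ and columns indexed by $(x_{i+1}, \dots, x_n)$
  has probabilistic rank at most $r$ over the reals.
\end{theorem}

We do not know how to prove the required mixing property for an arbitrary expander.
Instead, we design a graph whose mixing property reduces to the hardness of inner product.
Each symbol of Bob's seed is the corresponding symbol of Alice's seed plus an inner product
of some of her other symbols with a short auxiliary string.
The symbols are produced in rounds, and each round uses only symbols that have not yet been overwritten.
This triangular form lets us condition on all earlier rounds and still be left with a two-party problem.
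The graph then replaces the expander in the recursion of \cite{INW94}.

\smallheadline{The Geometric Input}
The only recent result that we use is Theorem~\ref{thm:price} below.
It comes from the preprint \cite{Ope26}, and we quote it in the form given in \cite{Wun26}.
We do not reprove it, and all of our main results depend on it.

\subsection{Fooling Nondeterministic Branching Programs}

At every cut, a nondeterministic program of width $w$ is a union of $w$ rectangles.
Such a union has probabilistic rank $2^{O(\log^2 w)}$, and we obtain the following.

\begin{theorem}[informal]
  \label{thm:nondet-informal}
  Nondeterministic read-once branching programs of length $n$ and width $w$, in a known variable order,
  are $\epsilon$-fooled by an explicit generator of seed length $\mathrm{polylog}(nw) \cdot \log(1/\epsilon)$.
\end{theorem}

As with Nisan's generator, this gives a derandomization in small space.
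Let $\BPNL$ be the class of languages decided with bounded error by the following game.
Arthur writes polynomially many random bits on a read-once tape.
Merlin, who sees the whole tape, then chooses the nondeterministic moves of a logarithmic-space machine.
We show in Corollary~\ref{cor:space} that every language in $\BPNL$ can be decided deterministically in polylogarithmic space.

\subsection{Fooling Circuits of Halfspaces}

Halfspaces and symmetric gates have efficient randomized protocols under every partition of the variables.
Small probabilistic rank is preserved by constant-depth circuits, so the same generator applies.

\begin{theorem}[informal]
  \label{thm:circuit-informal}
  For every constant $d$, depth-$d$ circuits of size $s \ge n$ over halfspaces and symmetric gates
  are $\epsilon$-fooled by an explicit generator of seed length $(\log s)^{O(d)} \cdot \log(1/\epsilon)$.
\end{theorem}

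The number of halfspaces is limited only by the size, their weights are arbitrary, and the order of the variables plays no role.
In the special case where all bottom gates are parities,
one can also use the polynomial method over $\F_2$ (see \cite{FSUV13}), and we make no claim of priority for that case.

\subsection{Correlation with Inner Product}

Our hybrid argument has polynomially many steps.
A lower bound for constant error is therefore not enough, and we use the following estimate.

\begin{theorem}[informal]
  \label{thm:corr-informal}
  A Boolean matrix of probabilistic rank $r \ge 2$ over the reals
  has correlation at most $O(1) \cdot 2^{-\Omega(\ell / \log^2 r)}$ with the inner product function on $\ell$ bits.
\end{theorem}

The tools in its proof are not ours.
We follow Sections 5.2 and 6 of Wunderlich \cite{Wun26},
who credits the two tensor networks to \cite{KT26}, the random translations to \cite{AW17},
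and the Fourier conjugations to OpenAI.
A weaker correlation bound for our circuit classes is implicit in his Theorem 1.2.
We apply these tools directly, on a rectangle of width $\Theta(1/\log r)$.
The resulting exponent is linear in $\ell$, which is why our seed length is linear in $\log(1/\epsilon)$.

\subsection{Preliminaries and Notations}

Logarithms are to base two, and $[m] = \{1, \dots, m\}$.
Expectations are over the uniform distribution unless we say otherwise.
A matrix is \emph{Boolean} if its entries lie in $\bits$.
A \emph{rectangle} is a Boolean matrix of rank at most one.
We write $H_\ell(x,y) = (-1)^{x \cdot y}$ for $x, y \in \F_2^\ell$.

A \emph{nondeterministic read-once branching program} of length $n$ and width $w$
is a directed graph with layers $0, \dots, n$, each having at most $w$ vertices.
Every edge goes from some layer $i-1$ to layer $i$ and is labelled by a value of $x_i$.
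A vertex may have any number of outgoing edges with either label.
The program accepts $x$ if some path consistent with $x$ leads from the start vertex in layer $0$ to an accepting vertex in layer $n$.

A \emph{halfspace} is a function $\mathbf 1[\sum_i a_i x_i \ge \theta]$ with real $a_i$ and $\theta$.
A \emph{symmetric gate} is a symmetric function of a set of literals.
A \emph{depth-$d$ circuit of size $s$ over} a class of functions
consists of at most $s$ functions from the class, which feed at most $s$ AND and OR gates of unbounded fan-in arranged in depth $d$.
Negations are free.

\subsection{Organization}

Section~\ref{sec:generator} constructs the generator and proves Theorem~\ref{thm:main-informal}, given the correlation bound.
Section~\ref{sec:correlation} proves the correlation bound.
Section~\ref{sec:applications} derives Theorems~\ref{thm:nondet-informal} and~\ref{thm:circuit-informal} and the simulation of $\BPNL$.
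Section~\ref{sec:conclusions} lists some open problems.

\section{Proof of the Main Theorem}
\label{sec:generator}

It is convenient to measure probabilistic rank on a logarithmic scale.

\begin{definition}
  Let $F$ be a Boolean matrix.
  Let $r$ be the least integer for which there is a random real matrix $A$, always of rank at most $r$,
  such that $\Pr_A[A(x,y) \ne F(x,y)] \le 1/16$ for every entry $(x,y)$.
  We put $\pr(F) := \log(1 + r)$.

  For $f \colon \bits^n \to \bits$ and $0 \le i \le n$,
  let $f^{(i)}$ be the matrix of $f$ with rows indexed by the first $i$ variables and columns indexed by the others.
  We put $\pr(f) := \max_i \pr(f^{(i)})$.
\end{definition}

Deleting, repeating and permuting rows or columns cannot increase rank.
This gives the following fact.

\begin{fact}
  \label{fact:substitution}
  If $F'(x,y) = F(\alpha(x), \beta(y))$ for arbitrary maps $\alpha$ and $\beta$, then $\pr(F') \le \pr(F)$.
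  In particular, $\pr(f)$ does not increase when we fix a prefix or a suffix of the variables of $f$, or append dummy variables.
\end{fact}

We now state the main theorem and the correlation bound on which it rests.

\begin{theorem}[Theorem~\ref{thm:main-informal}, restated formally]
  \label{thm:main}
  For all integers $n \ge 2$ and $D \ge 1$ and all $0 < \epsilon < 1$,
  there is a generator $G \colon \bits^s \to \bits^n$ with
  \[
    s = O\bigl( D^4 \cdot \log(2D \log n) \cdot \log n \cdot \log(n/\epsilon) \bigr)
  \]
  that $\epsilon$-fools every $f \colon \bits^n \to \bits$ with $\pr(f) \le D$.
  Each output bit of $G$ can be computed in time $\mathrm{poly}(s)$ and space $O(s)$.
\end{theorem}

\begin{theorem}[Theorem~\ref{thm:corr-informal}, restated formally]
  \label{thm:corr}
  Let $\ell \ge 1$ and $D \ge 1$, and let $F$ be a Boolean matrix on $\F_2^\ell \times \F_2^\ell$ with $\pr(F) \le D$.
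  Then
  \[
    \Bigl| \Exp_{x,y} \bigl[ F(x,y) H_\ell(x,y) \bigr] \Bigr| \le 2^{15 - \ell / (2^{19} D^2)}.
  \]
\end{theorem}

\smallheadline{Recycling a Seed}
Fix $D$, and put $h := 2^{24} D^2$.
Let $\F$ be the field with $2^t$ elements, where $t \ge 1$ will be chosen later.
For $a, y \in \F^h$ we write $\langle a, y \rangle = \sum_j a_j y_j$.
For every $m \ge 1$ we define a map $E_m$ that sends $u \in \F^m$ and a short auxiliary string to a vector $v \in \F^m$.

The coordinates are first scheduled into rounds.
Let $R_1 := [m]$.
As long as $|R_l| \ge h+1$, round $l$ proceeds as follows.
List $R_l$ in increasing order and cut off $\lfloor |R_l| / (h+1) \rfloor$ disjoint blocks of $h+1$ consecutive elements of the list.
The first element $i$ of a block is a \emph{target} of round $l$, and the other $h$ elements of the block form its \emph{source set} $S_i$.
Let $R_{l+1}$ be $R_l$ with the targets removed.

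Let $L$ be the number of rounds.
Every round removes at least a $1/(2h+2)$ fraction of the remaining coordinates, so
\begin{equation}
  \label{eq:rounds}
  L \le 1 + 2(h+1) \ln m
  \qquad \text{and} \qquad
  |R_{L+1}| \le h.
\end{equation}
The auxiliary string $y$ consists of vectors $y_1, \dots, y_L \in \F^h$ and one element $y'_i \in \F$ for each $i \in R_{L+1}$.
It has at most $h(L+1)$ field elements.
The output $v = E_m(u,y)$ is given by
\[
  v_i :=
  \begin{cases}
    u_i + \langle u_{S_i}, y_l \rangle & \text{if $i$ is a target of round $l$,} \\
    y'_i & \text{if $i \in R_{L+1}$.}
  \end{cases}
\]
Two properties of the schedule matter.
The blocks of a single round are disjoint, and a target of round $l$ has its source set inside $R_{l+1}$.

\begin{lemma}
  \label{lemma:recycle}
  Let $F$ be a Boolean matrix on $\F^m \times \F^m$ with $\pr(F) \le D$. Then
  \[
    \Bigl| \Exp_{u,y} \bigl[ F(u, E_m(u,y)) \bigr] - \Exp_{u,v} \bigl[ F(u,v) \bigr] \Bigr| \le m 2^{-t}.
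  \]
\end{lemma}

\begin{proof}
  List the targets as $i_1, \dots, i_K$, with earlier rounds first.
  In the $j$th hybrid distribution on pairs $(u,v)$,
  the vector $u$ is uniform, the coordinates $v_{i_1}, \dots, v_{i_j}$ are computed as in $E_m$,
  and all other coordinates of $v$ are uniform and independent.
  Hybrid $0$ is uniform, and hybrid $K$ is the distribution of $(u, E_m(u,y))$.
  Since $K \le m$, it suffices to show that $F$ distinguishes hybrids $j-1$ and $j$ with advantage at most $2^{-t}$.

  Write $i = i_j$, let $l$ be its round, and let $T := [m] \setminus R_l$ be the set of targets of earlier rounds.
  Fix every part of the auxiliary string except $y_l$.
  We claim that the map $u \mapsto (v_T, u_{R_l})$ is now a bijection that does not depend on $y_l$.
  Indeed, the source set of a target of round $l' < l$ lies in $R_{l'+1}$.
  We can therefore recover $u_T$ from $(v_T, u_{R_l})$ by processing the rounds $l-1, l-2, \dots, 1$ in this order.
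  Thus $v_T$, $u_{R_l}$ and $y_l$ are uniform and independent.

  Now fix $v_T$, all coordinates of $u_{R_l}$ outside $S_i$, and all coordinates of $v$ that are uniform in both hybrids.
  The vectors $a := u_{S_i}$ and $y_l$ remain uniform and independent.
  By the claim, $u$ is a function of $a$ alone.
  If $i'$ is a target of round $l$ that precedes $i$, then its block is disjoint from $S_i$.
  Hence $u_{i'}$ and $u_{S_{i'}}$ have been fixed, and $v_{i'}$ is a function of $y_l$ alone.
  So all coordinates of $v$ other than $v_i$ are functions of $y_l$ alone.

  For $c \in \F$, let $F_c(a, y_l)$ be the value of $F(u,v)$ when $v_i$ is set to $c$.
  Fact~\ref{fact:substitution} gives $\pr(F_c) \le D$.
  Let $\Tr \colon \F \to \F_2$ be the trace.
  Under the present conditioning, the difference between the two hybrids is
  \begin{align*}
    & \sum_{c \in \F} \Exp_{a, y_l} \Bigl[ F_c(a,y_l) \bigl( \mathbf 1[u_i + \langle a, y_l \rangle = c] - 2^{-t} \bigr) \Bigr] \\
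    & \qquad = 2^{-t} \sum_{c \in \F} \sum_{\lambda \in \F \setminus \{0\}} (-1)^{\Tr(\lambda(u_i + c))}
      \Exp_{a, y_l} \Bigl[ F_c(a,y_l) \, (-1)^{\Tr(\lambda \langle a, y_l \rangle)} \Bigr].
  \end{align*}
  For $\lambda \ne 0$, the form $\Tr(\lambda \langle a, y_l \rangle)$ is a nondegenerate $\F_2$-bilinear form in dimension $ht$.
  After a permutation of the rows it is the standard inner product.
  By Theorem~\ref{thm:corr}, each of the last expectations is at most $2^{15 - ht/(2^{19} D^2)} = 2^{15 - 32t}$ in absolute value.
  The difference is therefore at most $2^{t + 15 - 32t} \le 2^{-t}$ in absolute value.
  Averaging over the fixed values completes the proof.
\end{proof}

\smallheadline{The Recursion}
It remains to apply Lemma~\ref{lemma:recycle} along a binary tree, as in \cite{INW94}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  If $D > n$, the identity map is a suitable generator, so assume $D \le n$.
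  After appending dummy variables, we may assume that $n = 2^k$ with $k \ge 1$.
  Put
  \[
    \Lambda := \ln(2hk), \qquad \sigma := \lceil 18 h^2 \Lambda \rceil, \qquad m_j := 1 + j\sigma \quad (0 \le j \le k).
  \]
  We have $m_k \le 20 k h^2 \Lambda \le 40 k^2 h^3 \le (2hk)^4$, and hence $\ln m_k \le 4\Lambda$.
  By \eqref{eq:rounds}, for every $m \le m_k$ the auxiliary string of $E_m$ has at most $2h + 16 h^2 \Lambda \le \sigma$ field elements.
  We regard it as an element of $\F^\sigma$ and ignore the unused entries.
  Let $t$ be the least integer of the form $2 \cdot 3^b$, with $b \ge 0$ an integer, such that $2^t \ge n m_k / \epsilon$.
  Since $D \le n$, we have $t = O(\log(n/\epsilon))$.

  Define $G_j \colon \F^{m_j} \to \bits^{2^j}$ as follows.
  The map $G_0$ outputs the first bit of its seed, and
  \[
    G_{j+1}(u, y) := \bigl( G_j(u), \; G_j(E_{m_j}(u,y)) \bigr)
    \qquad (u \in \F^{m_j}, \ y \in \F^\sigma).
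  \]
  We show by induction that $G_j$ fools every $f$ on $2^j$ variables with $\pr(f) \le D$,
  with error at most $\epsilon_j := (2^j - 1) m_k 2^{-t}$.
  The case $j = 0$ is clear.

  Let $f$ have $2^{j+1}$ variables.
  The matrix $F(u,v) := f(G_j(u), G_j(v))$ satisfies $\pr(F) \le D$ by Fact~\ref{fact:substitution}.
  By Lemma~\ref{lemma:recycle}, replacing $E_{m_j}(u,y)$ by an independent uniform $v$ changes the expectation by at most $m_k 2^{-t}$.
  Fixing either half of the input of $f$ leaves a function with $\pr \le D$.
  So the induction hypothesis lets us replace $G_j(u)$, and then $G_j(v)$, by uniform strings, at a cost of $\epsilon_j$ each.
  The total error is at most $2\epsilon_j + m_k 2^{-t} = \epsilon_{j+1}$.

  We take $G := G_k$.
  Its error is at most $\epsilon$, and its seed length is $s = m_k t = O(k h^2 \Lambda t)$, as claimed.
  The polynomial $X^t + X^{t/2} + 1$ is irreducible over $\F_2$ for our choice of $t$, so arithmetic in $\F$ is explicit.
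  To compute one output bit, we descend the $k$ levels of the recursion,
  replacing the current seed $(u,y)$ by either $u$ or $E_{m_j}(u,y)$.
  This takes time $\mathrm{poly}(s)$ and space $O(s)$.
\end{proof}

\section{Correlation with Inner Product}
\label{sec:correlation}

In this section we prove Theorem~\ref{thm:corr}.
We attach a tensor to every matrix and bound its \emph{price} from both sides.
A matrix of small probabilistic rank has a low price, whereas every good approximation of $H_\ell$ has a high price.
An average of translates converts correlation with $H_\ell$ into such an approximation.

A \emph{placed tensor} is a complex tensor with one finite-dimensional factor at each of finitely many sites in the Euclidean plane.
When we take tensor products, factors at the same site are grouped together.
A \emph{wire with $q$ labels} between two sites is the tensor $\sum_{i=1}^q e_i \otimes e_i$ placed at these sites.
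An operator on $\mathbb C^N \otimes \mathbb C^N$ is a tensor with two input legs and two output legs.
To \emph{place it on a rectangle} means to put the input legs at the upper left and upper right corners,
and the corresponding output legs directly below them at the lower corners.

\begin{theorem}[OpenAI \cite{Ope26}, as stated in {\cite[Section 3 and Lemma 3.1]{Wun26}}]
  \label{thm:price}
  There is a function $\price$ from placed tensors to $\mathbb R \cup \{-\infty\}$, with $\price(0) = -\infty$, that has the following properties.
  \begin{enumerate}
    \item
      A wire with $q$ labels and length $\delta$ has price $\delta \log q$.
      Moreover, $\price(T \otimes T') \le \price(T) + \price(T')$.
    \item
      Applying a linear map at each site does not increase the price.
      This includes contracting two legs at the same site.
      Adjoining one-dimensional factors and multiplying by a nonzero scalar preserve the price.
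    \item
      If $T_1, \dots, T_q$ have the same format on a set of sites whose convex hull has semiperimeter $\Delta > 0$, then
      $\price(T_1 + \dots + T_q) \le \max_i \price(T_i) + \Delta \log q$.
    \item
      Let $\ell \ge 1$ and $N = 2^\ell$, and let $Y$ be the swap operator $e_x \otimes e_y \mapsto e_y \otimes e_x$ on $\mathbb C^N \otimes \mathbb C^N$.
      Let $X$ be an operator with entries in $2^{-6\ell}\Z$ such that $\|X - Y\|_F \le \|Y\|_F / 64$, where $\|\cdot\|_F$ is the Frobenius norm.
      If $X$ is placed on a rectangle of height $3$ and width $0 < \eta \le 1$, then
      $\price(X) \ge 2\ell \sqrt{9 + \eta^2} - 32$.
  \end{enumerate}
\end{theorem}

Item 4 is the special case of \cite[Lemma 3.1]{Wun26} in which the divisible error term is zero.

For the rest of the section, let $N = 2^\ell$ and $H = H_\ell$.
For an $N \times N$ matrix $M$, let $C(M)$ be the diagonal operator $e_x \otimes e_y \mapsto M(x,y) \, e_x \otimes e_y$.
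Fix $0 < \eta \le 1$ and a rectangle of height $3$ and width $\eta$, and cut it into three stacked rectangles of height $1$.
Let $p(M)$ be the largest of the three prices obtained by placing $C(M)$ on one of them.
Each of these rectangles has semiperimeter at most $2$, so item 3 gives
\begin{equation}
  \label{eq:sum}
  p(M_1 + \dots + M_q) \le \max_i p(M_i) + 2 \log q.
\end{equation}

\smallheadline{The Upper Bound}
We first reduce the error in the definition of probabilistic rank.
Here and below, products of matrices inside a polynomial are entrywise, and we use that rank is submultiplicative under such products.

\begin{fact}
  \label{fact:amplify}
  Let $\pr(F) \le D$, and let $\tau \ge 1$ be an integer.
  There is a random real matrix of rank at most $2^{D\tau}$ that differs from $F$ at each entry with probability at most $2^{-\tau}$.
\end{fact}

\begin{proof}
  Take independent copies $A_1, \dots, A_\tau$ of the random matrix in the definition, each of rank at most $r \le 2^D - 1$.
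  Let $g$ be the multilinear polynomial that computes strict majority on $\bits^\tau$.
  The matrix $g(A_1, \dots, A_\tau)$ has rank at most $\sum_{S \subseteq [\tau]} r^{|S|} \le 2^{D\tau}$.
  If more than half of the arguments of $g$ are set to the same bit,
  the remaining multilinear polynomial equals that bit on the Boolean cube, and hence everywhere.
  So an entry can be wrong only if at least half of the copies are wrong there.
  This has probability at most $2^\tau \cdot 16^{-\tau/2} = 2^{-\tau}$.
\end{proof}

\begin{lemma}
  \label{lemma:upper}
  If $\pr(F) \le D$ and $\eta = 1/(80D)$, then $p(F) \le 2\ell + \ell \eta^2/20 + 3$.
\end{lemma}

\begin{proof}
  Put $\tau := \lceil 4\ell\eta^2 \rceil$.
  By Fact~\ref{fact:amplify} and averaging, we can write $F = A + B$,
  where $\rank A \le 2^{D\tau}$ and $B$ has at most $2^{2\ell - \tau}$ nonzero entries.
  We build $C(A)$ and $C(B)$ from wires, on any one of the three rectangles.

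  Write $A(x,y) = \sum_j \alpha_j(x) \beta_j(y)$ with at most $2^{D\tau}$ terms.
  Take a wire labelled by $x$ along the left side, a wire labelled by $y$ along the right side, and a wire labelled by $j$ along the top.
  Apply $e_x \otimes e_j \mapsto \alpha_j(x) e_x$ at the upper left corner and $e_y \otimes e_j \mapsto \beta_j(y) e_y$ at the upper right corner.
  The result is $C(A)$.
  Items 1 and 2 give
  \[
    p(A) \le 2\ell + \eta D \tau = 2\ell + \tau/80 \le 2\ell + \ell\eta^2/20 + 1.
  \]

  For $B$, add two sites on the vertical center line of the rectangle, at heights $1/4$ and $3/4$.
  Join them by a wire labelled by the pairs in the support of $B$.
  Join the upper new site to the two upper corners, and the lower new site to the two lower corners, by wires with $N$ labels.
  At each new site, apply the linear functional that tests whether the pair on the central wire equals the pair of labels on the other two wires.
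  At the upper new site, also multiply by the corresponding entry of $B$.
  The result is $C(B)$, and therefore
  \[
    p(B) \le \frac{2\ell - \tau}{2} + 4\ell \sqrt{\frac{1}{16} + \frac{\eta^2}{4}}
    \le 2\ell - \frac{\tau}{2} + 2\ell\eta^2 \le 2\ell.
  \]
  The lemma follows from \eqref{eq:sum} with two summands.
\end{proof}

\smallheadline{The Lower Bound}
For a matrix $M$, write $\|M\|_{L^6} := (\Exp_{x,y} |M(x,y)|^6)^{1/6}$.

\begin{lemma}
  \label{lemma:lower}
  If $M$ has entries in $2^{-\ell}\Z$ and $\|M - H\|_{L^6} \le 1/200$, then $p(M) \ge 2\ell + \ell\eta^2/10 - 11$.
\end{lemma}

\begin{proof}
  Let $W := N^{-1/2} H$, which is a symmetric orthogonal matrix, and define the operators
  \[
    U_1(M) = U_3(M) := (I \otimes W) \, C(M) \, (I \otimes W),
    \qquad
    U_2(M) := (W \otimes I) \, C(M) \, (W \otimes I).
  \]
  By orthogonality of characters, $U_1(H)$ permutes the basis by $(x,y) \mapsto (x, x+y)$,
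  and $U_2(H)$ permutes it by $(x,y) \mapsto (x+y, y)$.
  Hence $U_3(H) U_2(H) U_1(H)$ is the swap $Y$.

  Put $X := U_3(M) U_2(M) U_1(M)$.
  Each factor has entries in $2^{-2\ell}\Z$, so $X$ has entries in $2^{-6\ell}\Z$.
  Let $\|\cdot\|_{S_b}$ denote the Schatten $b$-norm, normalized so that unitary operators have norm one.
  Unitary invariance gives $\|U_i(M) - U_i(H)\|_{S_6} = \|M - H\|_{L^6} \le 1/200$.
  Expand $X$ around the three unitary operators $U_i(H)$, and apply H\"older's inequality to each of the seven error terms.
  We obtain
  \[
    \frac{\|X - Y\|_F}{\|Y\|_F} = \|X - Y\|_{S_2} \le \Bigl(1 + \frac{1}{200}\Bigr)^3 - 1 < \frac{1}{64}.
  \]

  Place $U_1(M)$, $U_2(M)$ and $U_3(M)$ on the three stacked rectangles, from top to bottom.
  Each is obtained from $C(M)$ by linear maps at the corners, so each has price at most $p(M)$.
  Contracting legs at the shared corners yields $X$, placed on the rectangle of height $3$.
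  By items 1, 2 and 4,
  \[
    3\, p(M) \ge \price(X) \ge 2\ell\sqrt{9 + \eta^2} - 32.
  \]
  Finally, $2\sqrt{1 + \eta^2/9} \ge 2 + \eta^2/9 - \eta^4/324 \ge 2 + \eta^2/10$.
\end{proof}

We can now compare the two bounds.

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
  Let $\eta := 1/(80D)$.
  Write $\Exp[F H] = \zeta\mu$ with $\zeta \in \{\pm 1\}$ and $0 \le \mu \le 1$. We may assume that $\mu > 0$.
  For $a, b \in \F_2^\ell$, define the translate
  \[
    F_{a,b}(x,y) := \zeta \, (-1)^{a \cdot y + b \cdot x + a \cdot b} \, F(x+a, y+b).
  \]
  The tensor $C(F_{a,b})$ arises from $C(F)$ by relabelling and changing signs at the corners, so $p(F_{a,b}) \le p(F)$.
  Also, $H(x,y) F_{a,b}(x,y) = \zeta H(x+a, y+b) F(x+a, y+b)$.
  Therefore $\Exp_{a,b} [F_{a,b}(x,y)] = \mu H(x,y)$ at every entry.

  Let $q$ be the least power of two that is at least $2^{20}/\mu^2$, and let $\gamma := 2^{-9} \lfloor 2^9/\mu \rfloor$.
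  Then $q \le 2^{21}/\mu^2$ and $0 \le 1 - \gamma\mu \le 2^{-9}$.
  Choose $q$ independent uniform pairs $(a_i, b_i)$, and put
  \[
    M := \frac{\gamma}{q} \sum_{i=1}^q F_{a_i, b_i}, \qquad Z := M - \gamma\mu H.
  \]
  Each entry of $Z$ is an average of $q \ge 2^{20}\gamma^2$ independent centered variables, each ranging over an interval of length $2\gamma$.
  Hoeffding's inequality gives $\Pr[|Z(x,y)| > z] \le 2 \exp(-2^{19} z^2)$.
  Integrating against $6z^5 \, dz$, we get $\Exp |Z(x,y)|^6 \le 12 \cdot 2^{-57} \le (3 \cdot 2^{-10})^6$.
  We can thus fix the pairs so that
  \[
    \|M - H\|_{L^6} \le 3 \cdot 2^{-10} + 2^{-9} \le 1/200.
  \]

  Suppose first that $2^9 q \le 2^\ell$.
  Then $M$ has entries in $2^{-\ell}\Z$.
  Lemma~\ref{lemma:lower}, inequality \eqref{eq:sum} and Lemma~\ref{lemma:upper} give
  \[
    2\ell + \frac{\ell\eta^2}{10} - 11 \le p(M) \le 2\ell + \frac{\ell\eta^2}{20} + 3 + 2\log q,
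  \]
  so $\log q \ge \ell\eta^2/40 - 7$.
  If instead $2^9 q > 2^\ell$, then $\log q > \ell - 9$.
  In both cases,
  \[
    21 + 2\log(1/\mu) \ge \log q \ge \ell\eta^2/40 - 9.
  \]
  Hence $\log(1/\mu) \ge \ell\eta^2/80 - 15 \ge \ell/(2^{19} D^2) - 15$.
\end{proof}

\begin{remark}
  The power $D^2$ in Theorem~\ref{thm:corr} cannot be replaced by a smaller power of $D$.
  The Boolean matrix $(1 + H_\ell)/2$ has correlation at least $1/2$ with $H_\ell$,
  and Alman and Williams \cite{AW17} showed that its probabilistic rank is $2^{O(\sqrt \ell \log \ell)}$.
\end{remark}

\section{Branching Programs and Circuits}
\label{sec:applications}

To apply Theorem~\ref{thm:main}, we need upper bounds on $\pr(f)$.
They follow in a standard way from probabilistic polynomials.

\begin{fact}[Beigel, Reingold and Spielman \cite{BRS91}; Tarui \cite{Tar93}]
  \label{fact:or}
  For all integers $s \ge 2$ and $\tau \ge 1$, there is a random real polynomial of degree $O(\tau \log s)$ in $s$ variables
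  that agrees with the OR function at each point of $\bits^s$ with probability at least $1 - 2^{-\tau}$.
\end{fact}

\begin{lemma}
  \label{lemma:closure}
  Fix $d \ge 1$, and let $s \ge 2$ and $D_0 \ge 1$.
  Suppose that $F$ is computed entrywise by a depth-$d$ circuit of size $s$ over Boolean matrices with $\pr \le D_0$.
  Then $\pr(F) = O(D_0 \log^{2d} s)$.
\end{lemma}

\begin{proof}
  By Fact~\ref{fact:amplify}, we can replace each bottom matrix by a random matrix of rank at most $\rho = 2^{O(D_0 \log s)}$ and error at most $1/(64s)$.
  By Fact~\ref{fact:or} and De Morgan's law, we can replace each gate other than the output gate
  by a random polynomial of degree $O(\log^2 s)$ and error at most $1/(64s)$.
  For the output gate we use degree $O(\log s)$ and error at most $1/64$.

  Consider a fixed entry.
  The composition is correct there if every bottom matrix is correct and every polynomial is correct on the true inputs of its gate.
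  By a union bound, this fails with probability at most $3/64 < 1/16$.
  The composition is a polynomial of degree at most $\Delta = O(\log^{2d-1} s)$ in at most $s$ matrices of rank at most $\rho$.
  Padding each monomial with all-ones factors shows that its rank is at most $(1 + s\rho)^\Delta = 2^{O(D_0 \log^{2d} s)}$.
\end{proof}

\begin{theorem}[Theorem~\ref{thm:nondet-informal}, restated formally]
  \label{thm:nondet}
  For all $w \ge n \ge 4$ and $0 < \epsilon < 1$,
  nondeterministic read-once branching programs of length $n$ and width $w$
  are $\epsilon$-fooled by an explicit generator of seed length
  \[
    O\bigl( \log^8 w \cdot \log\log w \cdot \log n \cdot \log(n/\epsilon) \bigr).
  \]
\end{theorem}

\begin{proof}
  Let $f$ be computed by such a program, and fix $i$.
  The program accepts if and only if, for some vertex in layer $i$,
  the prefix $(x_1, \dots, x_i)$ can lead from the start to that vertex and the remaining bits can lead from it to acceptance.
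  So $f^{(i)}$ is an OR of at most $w$ rectangles.
  Lemma~\ref{lemma:closure} with $d = D_0 = 1$ gives $\pr(f) = O(\log^2 w)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{theorem}[Theorem~\ref{thm:circuit-informal}, restated formally]
  \label{thm:circuit}
  Fix $d \ge 1$.
  For all $s \ge n \ge 4$ and $0 < \epsilon < 1$,
  depth-$d$ circuits of size $s$ over halfspaces and symmetric gates in $n$ variables
  are $\epsilon$-fooled by an explicit generator of seed length
  \[
    O\bigl( \log^{8d+4} s \cdot \log\log s \cdot \log n \cdot \log(n/\epsilon) \bigr).
  \]
\end{theorem}

\begin{proof}
  The acceptance matrix of a deterministic protocol of cost $c$ is a sum of at most $2^c$ rectangles.
  Hence a matrix with a public-coin protocol of cost $c$ and error $1/16$ has $\pr \le c + 1$.

  Fix a cut of the variables.
  A symmetric gate has a protocol of cost $O(\log n)$, in which Alice sends the number of her true literals.
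  A halfspace compares a real number known to Alice with a real number known to Bob.
  At most $2^{n+1}$ numbers can occur, and the players can replace them by their positions in sorted order.
  This is the greater-than problem on $n+1$ bits, which has public-coin cost $O(\log n)$ \cite{Nis93}.

  Lemma~\ref{lemma:closure} with $D_0 = O(\log n)$ now gives $\pr(f) = O(\log^{2d+1} s)$ for the function $f$ computed by the circuit.
  Theorem~\ref{thm:main} completes the proof.
\end{proof}

\begin{remark}
  The bottom gates in Theorem~\ref{thm:circuit} may also be nondeterministic read-once branching programs of width $s$,
  provided that all of them read the variables in the order $x_1, \dots, x_n$.
  In that case $D_0 = O(\log^2 s)$, and the exponent $8d+4$ becomes $8d+8$.
\end{remark}

Finally, we turn to Arthur--Merlin games.
Consider a nondeterministic logarithmic-space machine with an extra one-way read-only tape that holds a string $\rho$ of polynomial length.
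A language is in $\BPNL$ if there is such a machine for which the probability, over uniform $\rho$, that an accepting computation exists
is at least $2/3$ on inputs in the language and at most $1/3$ on all other inputs.

\begin{corollary}
  \label{cor:space}
  $\BPNL \subseteq \mathsf{DSPACE}(\log^{10} n \cdot \log\log n)$.
\end{corollary}

\begin{proof}
  We may assume that the machine reads all of $\rho$ before it accepts.
  Fix an input of length $n$.
  As a function of $\rho$, acceptance is computed by a nondeterministic read-once branching program of length and width $\mathrm{poly}(n)$.
  The vertices in layer $i$ are the configurations reached immediately after reading the $i$th bit of $\rho$.
  By Theorem~\ref{thm:nondet}, this program is fooled with error $1/10$ by a generator $G$ of seed length $s = O(\log^{10} n \cdot \log\log n)$.

  For a fixed seed $z$, acceptance on $\rho = G(z)$ is a reachability question in a configuration graph of polynomial size.
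  The edges of this graph can be computed in space $O(s)$,
  so Savitch's algorithm \cite{Sav70} answers the question in space $O(s + \log^2 n)$.
  We run through all seeds and take the majority of the answers.
\end{proof}

\section{Concluding Remarks}
\label{sec:conclusions}

We have shown that nondeterministic read-once branching programs and constant-depth circuits of halfspaces
can be fooled with polylogarithmic seed length.
We have not tried to optimize the exponents.
For polynomial width and inverse-polynomial error, Theorem~\ref{thm:nondet} gives seed length $\widetilde O(\log^{10} n)$.
Can one match the $O(\log^2 n)$ that Nisan obtained for deterministic programs?

Lemma~\ref{lemma:recycle} uses the algebraic structure of the map $E_m$.
Does every sufficiently good spectral expander fool unions of rectangles?
A positive answer would show that the generator of \cite{INW94} already works for nondeterministic programs.

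Our generator for branching programs needs to know the order of the variables.
For deterministic programs, Forbes and Kelley \cite{FK18} removed this assumption by a Fourier-analytic argument.
Is there a generator with polylogarithmic seed length for nondeterministic programs in an unknown order?

\begin{thebibliography}{KKLMO20}

\bibitem[AW17]{AW17}
J.~Alman and R.~Williams.
Probabilistic rank and matrix rigidity.
In \emph{STOC}, 2017.

\bibitem[BRS91]{BRS91}
R.~Beigel, N.~Reingold, and D.~Spielman.
The perceptron strikes back.
In \emph{Structure in Complexity Theory}, 1991.

\bibitem[CQW26]{CQW26}
Y.~Cao, H.~Qi, and H.~Wang.
Separating $\mathsf{PH}^{\mathrm{cc}}$ from $\mathsf{PSPACE}^{\mathrm{cc}}$ via Walsh--Hadamard rigidity.
arXiv:2612.21418, 2026.

\bibitem[FK18]{FK18}
M.~A. Forbes and Z.~Kelley.
Pseudorandom generators for read-once branching programs, in any order.
In \emph{FOCS}, 2018.

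\bibitem[FSUV13]{FSUV13}
B.~Fefferman, R.~Shaltiel, C.~Umans, and E.~Viola.
On beating the hybrid argument.
\emph{Theory of Computing}, 9, 2013.

\bibitem[GOWZ10]{GOWZ10}
P.~Gopalan, R.~O'Donnell, Y.~Wu, and D.~Zuckerman.
Fooling functions of halfspaces under product distributions.
In \emph{CCC}, 2010.

\bibitem[INW94]{INW94}
R.~Impagliazzo, N.~Nisan, and A.~Wigderson.
Pseudorandomness for network algorithms.
In \emph{STOC}, 1994.

\bibitem[KKLMO20]{KKLMO20}
V.~Kabanets, S.~Koroth, Z.~Lu, D.~Myrisiotis, and I.~C. Oliveira.
Algorithms and lower bounds for De Morgan formulas of low-communication leaf gates.
In \emph{CCC}, 2020.

\bibitem[KT26]{KT26}
Kominers and Thaler.
Manuscript, 2026. Cited as reported in \cite{Wun26}.

\bibitem[LS11]{LS11}
S.~Lovett and S.~Srinivasan.
Correlation bounds for poly-size $\AC^0$ circuits with $n^{1-o(1)}$ symmetric gates.
In \emph{RANDOM}, 2011.

\bibitem[Nis92]{Nis92}
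N.~Nisan.
Pseudorandom generators for space-bounded computation.
\emph{Combinatorica}, 12(4), 1992.

\bibitem[Nis93]{Nis93}
N.~Nisan.
The communication complexity of threshold gates.
In \emph{Combinatorics, Paul Erd\H{o}s is Eighty}, volume~1, 1993.

\bibitem[Ope26]{Ope26}
OpenAI.
Euclidean geometry in the asymptotic spectrum of tensors.
Preprint, 2026.

\bibitem[OST19]{OST19}
R.~O'Donnell, R.~A. Servedio, and L.-Y. Tan.
Fooling polytopes.
In \emph{STOC}, 2019.

\bibitem[Raz03]{Raz03}
A.~A. Razborov.
Quantum communication complexity of symmetric predicates.
\emph{Izvestiya: Mathematics}, 67(1), 2003.

\bibitem[Sav70]{Sav70}
W.~J. Savitch.
Relationships between nondeterministic and deterministic tape complexities.
\emph{Journal of Computer and System Sciences}, 4(2), 1970.

\bibitem[ST18]{ST18}
R.~A. Servedio and L.-Y. Tan.
Luby--Veli\v{c}kovi\'c--Wigderson revisited: improved correlation bounds and pseudorandom generators for depth-two circuits.
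In \emph{RANDOM}, 2018.

\bibitem[Tar93]{Tar93}
J.~Tarui.
Probabilistic polynomials, $\AC^0$ functions and the polynomial-time hierarchy.
\emph{Theoretical Computer Science}, 113(1), 1993.

\bibitem[Vio07]{Vio07}
E.~Viola.
Pseudorandom bits for constant-depth circuits with few arbitrary symmetric gates.
\emph{SIAM Journal on Computing}, 36(5), 2007.

\bibitem[Wun26]{Wun26}
H.~Wunderlich.
Inner product is hard for randomized PP protocols.
arXiv:2612.35214, 2026.

\end{thebibliography}

\end{document}
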